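# A polynomial-time approximation scheme for two-dimensional guillotine knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the guillotine knapsack problem we cut a most profitable subset of given rectangles out of a rectangular sheet, using edge-to-edge cuts. The best known polynomial-time approximation ratio was $3+\varepsilon$. Ratio $1+\varepsilon$ was known only in pseudo-polynomial time. We give a deterministic polynomial-time approximation scheme (PTAS) for arbitrary profits and sizes, with or without rotations. This answers a question of Khan, Lonkar, Maiti, Sharma and Wiese.

## 1. Introduction

The input is a $W\times H$ sheet and $n$ rectangular items. Item $i$ has width $w_i$, height $h_i$ and profit $p_i$. All numbers are positive integers written in binary.

A *guillotine cut* divides a rectangle into two along an axis-parallel segment. A non-overlapping axis-parallel placement of items is a *guillotine packing* if recursive guillotine cuts separate all items without crossing any. We seek a guillotine packing of maximum profit OPT, using each item at most once. In the variant *with rotations*, items may be turned by $90^\circ$. The problem goes back to Gilmore and Gomory [7] and Christofides and Whitlock [3].

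**Previous results.**

- The best polynomial-time ratio known to us is $3+\varepsilon$, due to Jansen and Zhang [10]; see the account in [14].
- Abed et al. [1] gave a quasi-polynomial-time scheme for unit profits and quasi-polynomially bounded sizes.
- Khan, Maiti, Sharma and Wiese [14] gave a $(1+\varepsilon)$-approximation in pseudo-polynomial time. The existence of a PTAS is posed as an open problem in [13].
- Without the guillotine constraint, Kar, Khan and Wiese [11] obtain ratio $13/7+\varepsilon$. With rotations they obtain $1.497+\varepsilon$, and a PTAS for unit profits. These algorithms need not return guillotine packings.

**Theorem 1.** *For every fixed $\varepsilon>0$ there is a deterministic algorithm that computes a guillotine packing of profit at least $(1-\varepsilon)\mathrm{OPT}$ in time polynomial in the binary input length. This holds with and without rotations, and also for any fixed number of sheets of possibly different sizes.*

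No fully polynomial scheme exists unless P = NP. Indeed, packing unit-profit items $a_i\times1$ into a $B\times m$ sheet encodes 3-Partition, and scaling all widths makes rotations useless. The exponent of our running time is a very large function of $1/\varepsilon$.

**Method.** We start from the PTAS for packing a single L-shaped region, given in Ingala's thesis [9] and by Gálvez et al. [5]. Its key idea is to delete a cheap subsequence of items and use the freed space to round all coordinates into a polynomial-size set.

A near-optimal guillotine packing consists essentially of constantly many L-shapes [14]. The obstacle is that these compete for the same items. The dynamic program for one L reads horizontal items by width and vertical items by height, at a relative speed dictated by its geometry. Different L-shapes dictate different speeds. Several L-shapes could previously be handled only in pseudo-polynomial time [6].

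We overcome this in three steps.

1. We strengthen the deletion argument. Each L becomes a sequence of strips of roughly geometrically growing thickness, with spare room in every strip that holds several items (Lemma 2).
2. We use the spare room to empty every strip that is shorter and much thinner than some strip with spare room (Lemma 8).
3. We sweep all L-shapes at once, ordered by the *product* of their current horizontal and vertical scales. At every moment, the items already considered form only constantly many intervals of a sorted list (Lemma 9). A dynamic program can therefore remember them exactly.

The proof is self-contained. We write it for one sheet and discuss several sheets at the end.

## 2. Chains, bins and layouts

Assume that $1/\varepsilon\ge4$ is an integer and that every item fits in the sheet on its own. Put $N=\max(W,H)$. Hidden constants may depend on $\varepsilon$.

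**Chains.** A *chain* in $[0,X]\times[0,Y]$ is a sequence of *strips*, cut off one after another starting at *position* $(0,0)$. At position $(x,y)$ one may cut either of the following.

- A horizontal strip $[x,X]\times[y,y+t]$, of length $X-x$. The new position is $(x,y+t)$.
- A vertical strip $[x,x+t]\times[y,Y]$, of length $Y-y$. The new position is $(x+t,y)$.

Here $t>0$ is the *thickness*. We write $\ell(C)$ and $t(C)$ for the length and thickness of a strip $C$. The rectangle left at the end is the *hole*. The horizontal strips form one *arm* and the vertical strips form the other. Lengths are non-increasing along an arm.

The *length* of an object in a strip is its side parallel to the strip, and its *thickness* is its other side. A *single* is a strip holding at most one object. A *stack* is a strip holding a pile of objects, each no longer than the strip. The *fill* of a stack is the total thickness of its objects divided by its own thickness.

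A chain is *simple* if every strip is a single holding an item of the same thickness, and the item lengths within each arm differ by a factor of at most 2.

**Bins.** A *bin* with parameters $(a,b,a',b')$ is an $(a+a')\times(b+b')$ rectangle. It may hold any set of items with widths at most $a'$, heights at most $b'$ and total area at most $ab$. Its *fill* is that area divided by $ab$.

Next-Fit-Decreasing-Height [4] gives a guillotine packing of any such set: sort the items by non-increasing height and fill shelves from left to right. If a shelf other than the first has height $h$, then the previous shelf holds area at least $ah$. So the first shelf has height at most $b'$, and the others have total height at most $b$.

**Layouts.** A *box* is a rectangle with an arbitrary guillotine packing. A *layout* of a rectangle is a rooted tree of rectangles in which each node is one of the following:

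- a leaf, which is *waste* (empty), a bin, or a box;
- a guillotine cut, whose two pieces are its children;
- a chain, whose hole is its only child.

The *size* of a layout is its number of nodes, so a chain counts once however many strips it has. The items in a layout form a guillotine packing. Side lengths may be zero. A layout can be used in a larger rectangle after two *trimming* cuts, and we do this without further comment.

## 3. Rounding a chain

The next lemma strengthens the delete-and-shift argument of [5, 9]. We select the deleted subsequence by Graham's list scheduling [8].

**Lemma 2.** *Let $k\ge1$ be an integer, $\lambda=1/(4k)$ and $c=64k$. Consider a chain in an $X\times Y$ rectangle in which each strip holds one object of the same thickness, with a nonnegative profit.*

*After deleting at most a $1/k$ fraction of the profit, we can place the remaining objects in a new chain whose hole is at least as wide and at least as high. Each new strip is a single holding an object of the same thickness, or a stack of fill at most $1-1/c$.*

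*Each new strip $C$ has a scale $z(C)$, which is zero or an integer power of $1+\lambda$. Scales are non-decreasing along each arm, and the following hold in each arm.*

- **(R1)** *$t(C)\ge z(C)/c$.*
- **(R2)** *The strips up to and including $C$ consist of at most $2k$ singles, and further strips of total thickness $m\,z(C)/c$ for an integer $0\le m\le c^2$.*
- **(R3)** *If $z(C)>0$, there is a stack of scale $z(C)$ at or before $C$.*

*If the objects have integer thicknesses, all nonzero scales lie in $[1,\max(X,Y)]$.*

*Proof.* We modify one arm, and then treat the other in the same way. Let the objects of the arm have thicknesses $t_1,t_2,\dots$, in chain order. View them as jobs, and assign each in turn to a least loaded one of $k$ machines. Let $s_i$ be the start time of job $i$. These times are non-decreasing.

Delete the jobs of the machine with the least profit. Every machine has load at least $s_i$ when job $i$ is assigned, so

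$$\text{the deleted jobs preceding } i \text{ have total thickness at least } s_i. \tag{1}$$

Let $z_i$ be $s_i$ rounded down to an integer power of $1+\lambda$, with $z_i=0$ if $s_i=0$. *Phase $z$* consists of the jobs with $z_i=z$. Call job $i$ *big* if $t_i>\lambda z_i$, and *small* otherwise.

A machine receives at most one big job per phase, because its next job starts in a later phase. All jobs of phase 0 are big. The small jobs of phase $z>0$ run within $[z,(1+2\lambda)z]$, so their total thickness is at most $2k\lambda z=z/2$.

Consider a nonempty phase $z>0$. Let $E$ be the set of surviving big jobs that are last on their machines when this phase begins. Then $|E|\le k$. Let $U$ be the total thickness of all other surviving jobs from earlier phases, plus that of the surviving small jobs of this phase. Jobs of earlier phases start before time $z$, so

$$U\le k(1+\lambda)z+z/2\le(k+1)z .$$

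Choose $e\in[z/4,\;z/4+z/c)$ so that $U+e$ is a multiple of $z/c$. Let $e^-$ be the value chosen in the preceding nonempty phase, or 0 if that is phase 0. Since $1/c=\lambda/16$,

$$e-e^-\ \ge\ \frac z4-\frac{z}{1+\lambda}\Big(\frac14+\frac\lambda{16}\Big)=\frac{3\lambda z}{16(1+\lambda)}\ \ge\ \frac zc .$$

At the place in the chain where the phase begins, insert a stack holding its surviving small jobs. The thickness of this stack is their total thickness plus $e-e^-$. This is at most $z$, so the fill is at most $1-1/c$. Every surviving big job, including those of phase 0, stays in its place as a single. Each strip receives the scale of its phase.

We check feasibility. Objects move only to earlier places, where strips are at least as long. For a job $i$ in phase $z$, the new strips up to the place of $i$ have total thickness at most

$$(\text{surviving thickness among jobs }1,\dots,i)+z/2+e,$$

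where $e=0$ in phase 0. Since $z/2+e\le z\le s_i$, this is at most $t_1+\dots+t_i$ by (1). Hence neither the hole nor any strip of the other arm shrinks.

Properties (R1) and (R3) hold by construction. For (R2), omit the singles of $E$ and those of the current phase. The remaining strips have total thickness $U+e\le cz$. In phase 0 no strips remain. The last assertion of the lemma follows from the definition of $z_i$. ∎

The lemma has two consequences for each arm. Let $\theta\ge0$ and $\nu>0$.

- **(R4)** The strips of thickness at most $\theta$ have total thickness at most $2c^2\theta$.
- **(R5)** If all stacks in a prefix of the arm have thickness at most $\theta$, then at most $2k+c^2/\nu$ strips of that prefix have thickness at least $\nu\theta$.

For (R4), the last such strip has scale at most $c\theta$ by (R1). Then (R2) bounds the total by $(2k+c^2)\theta$.

For (R5), the last strip of the prefix has scale at most $c\theta$ by (R1) and (R3). By (R2), the prefix has total thickness at most $c^2\theta$ apart from at most $2k$ singles.

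## 4. Constantly many simple chains suffice

This section proves a variant of the structure theorem of [14], in the form we need. No item changes its orientation in this section, so we may scale the two axes independently.

A layout is *tidy* if all its chains are simple and all its bins have fill at most $1-\varepsilon/4$. Its *dead area* is the area of its strips and bins that is not covered by items. A rectangle is *$\delta$-thin for* a box $B$ if its width is at most $\delta w(B)$ or its height is at most $\delta h(B)$.

**Lemma 3.** *Let $0<\delta\le1/4$ and $0<\gamma\le1$. Any box $B$ can be replaced by a tidy layout of size $O_{\delta,\gamma}(1)$ that keeps at least a $1-\gamma$ fraction of the profit and has dead area at most $\gamma\cdot\mathrm{area}(B)$. Every box of this layout is $\delta$-thin for $B$.*

*Proof.* Scale $B$ to the unit square. Take a cutting tree in which each leaf is empty or is exactly an item. Starting at the root, process a node of dimensions $X\times Y$ as follows.

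If the node is $\delta$-thin for $B$, make it a box. Otherwise descend repeatedly to the larger child, as long as that child has width at least $(1-\delta)X$ and height at least $(1-\delta)Y$. After swapping the two sides of some cuts, the pieces cut off form a chain. Its hole is a leaf, or is cut into two pieces of area less than $(1-\delta)XY$ each. Process these two pieces recursively. A leaf becomes waste or a simple chain with one item.

Rectangles that are not thin have area above $\delta^2$. So the recursion has bounded depth and produces at most $J=O_\delta(1)$ chains of cut-off pieces.

Apply Lemma 2 with $k=\lceil1/\gamma\rceil$ to each of these chains. The objects are the pieces together with their contents. This is the only loss of profit.

Consider a resulting horizontal arm; vertical arms are symmetric. Its strips have length at least $3X/4$ and total thickness at most $\delta$. Let $\theta$ be the largest thickness of a stack in the arm, or 0 if there is none. Put

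$$\nu=\min\Big\{\frac1{18c^3},\ \frac{\gamma}{40c^2J}\Big\}.$$

Call a strip *light* if its thickness is below $\nu\theta$. By (R5), only constantly many strips are not light. These become boxes, and they are $\delta$-thin for $B$. By (R4), the light strips have total thickness $\tau\le2c^2\nu\theta$.

Suppose $\tau>0$. Remove from the light strips all items of width at most $X/2$. These have heights at most $\tau$ and total area at most $X\tau$. They therefore fit, with fill at most $1/2$, in a bin with parameters $(X/4,\,8\tau,\,X/2,\,\tau)$. This bin has width $3X/4$ and height $9\tau\le\theta/c$. Cut it out of the unused part of the thickest stack.

The items left in a light strip are wider than $X/2$, so their heights sum to at most the thickness of the strip. Replace the strip by one single per item. Nothing later in the chain shrinks.

The strips that are not light are now cut off by cut nodes. They split the chain into constantly many simple chains. Each arm contributes dead area at most $10\tau\le20c^2\nu$, so the total is at most $\gamma$. ∎

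**Lemma 4.** *In Lemma 3 we may also require that every item in a box is $\delta$-thin for that box.*

*Proof.* Put $r=\lceil2/\gamma\rceil$. In each of $r$ rounds, apply Lemma 3 with parameters $\delta$ and $\gamma/(2r)$ to all current boxes. Let $E_j$ be the set of items that, after round $j$, lie in a box for which they are not $\delta$-thin.

Such an item cannot lie in a box after any later round. So the sets $E_j$ are disjoint, and some $E_j$ carries at most a $\gamma/2$ fraction of the profit. Stop after that round and delete $E_j$. ∎

The next lemma uses the linear grouping of Kenyon and Rémila [12].

**Lemma 5.** *For $0<\delta\le1/4$ there is $\eta=\eta(\varepsilon,\delta)\in(0,\delta]$ with the following property. Suppose every item in a box $B$ has width at least $\delta w(B)$ and height at most $\eta h(B)$. Then $B$ can be replaced by a tidy layout of size $O_\delta(1)$ without boxes. This layout keeps at least a $1-2\varepsilon$ fraction of the profit and has dead area at most $(\varepsilon/4)\,\mathrm{area}(B)$.*

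*Proof.* Scale $B$ to the unit square and take $\eta\le\varepsilon$. Divide $B$ into horizontal bands of height $\varepsilon$. Each item meets the interiors of at most two bands. Delete the items meeting the cheapest band and close the gap. The packing now has height at most $1-\varepsilon$.

Separately, pile up the remaining items by non-increasing width. This pile has height at most $1/\delta$. Slice it at the multiples of $\varepsilon/2$ into layers $0,\dots,g$, where $g\le2/(\varepsilon\delta)$. For $1\le j\le g$, let $\omega_j$ be the smallest width in layer $j-1$. In the packing, narrow the slices of layer $j-1$ to width $\omega_j$ and label them $j$. Erase the slices of layer $g$.

A generic horizontal line meets at most $1/\delta$ slices. It therefore sees one of at most $S=(1+2/(\varepsilon\delta))^{1/\delta}$ multisets of labels. For each multiset, form a shelf whose height is the measure of the lines that see it. Cut this shelf into labelled columns of the corresponding widths.

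These shelves have total height at most $1-\varepsilon$, and the columns labelled $j$ have total height $\varepsilon/2$. Add a shelf of height $\varepsilon/2$ with a single full-width column labelled 0.

Lay the columns labelled $j$ end to end along layer $j$ of the pile. Assign each item to the column containing its bottom edge. The item is no wider than that column, and each column overflows by at most $\eta$. Raise the height of every shelf by $\eta$. Everything fits if $\eta\le\varepsilon/(2S+2)$.

Finally, cut each column into $O_\delta(1)$ piles in which the widths differ by a factor of at most $1+\varepsilon/4$. Trim each pile to its widest item. Each pile is a simple chain, and the dead area is as claimed. ∎

**Proposition 6.** *There is a constant $K=K(\varepsilon)$ such that the sheet has a tidy layout without boxes, of size at most $K$ and profit at least $(1-9\varepsilon)\mathrm{OPT}$.*

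*Proof.* Apply Lemma 4 with $\delta=\gamma=\varepsilon$ to an optimal packing. Scale each resulting box $B$ to the unit square and treat it as follows.

*Freeing area.* Every item of $B$ has area at most $\varepsilon$. Delete items in increasing order of profit per unit area until the total area is at most $1-\varepsilon$. If anything is deleted, it has area at most $2\varepsilon$ out of a total of at least $1/2$. So we lose at most a $4\varepsilon$ fraction of the profit.

*Separating small items.* Let $M(\delta)$ bound the size of a layout obtained by applying Lemma 4 with parameters $\eta(\varepsilon,\delta)$ and $\varepsilon/4$, followed by Lemma 5 in every box. Define

$$\delta_0=\tfrac14,\qquad \delta_{j+1}=\min\Big\{\frac{\delta_j}2,\ \frac{\varepsilon}{12M(\delta_j)}\Big\}.$$

For some $j<1/\varepsilon$, the items whose longer side lies in $(\delta_{j+1},\delta_j]$ carry at most an $\varepsilon$ fraction of the profit. Delete them. Put $\delta=\delta_j$, $\mu=\delta_{j+1}$ and $\eta=\eta(\varepsilon,\delta)$. Set aside the items with both sides at most $\mu$, and let $A$ be their total area.

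*Packing the other items.* Apply Lemma 4 with parameters $\eta$ and $\varepsilon/4$ to what remains. Consider a resulting box $B'$ with $h(B')\le\eta$; the case $w(B')\le\eta$ is symmetric. Its items have height at most $\delta$, and hence width above $\delta\ge\eta\,w(B')$. They are $\eta$-thin for $B'$, so their heights are at most $\eta h(B')$. Thus Lemma 5 applies to $B'$.

We obtain a layout of $B$ without boxes, with size at most $M(\delta)$ and dead area at most $\varepsilon/2$. Its waste leaves therefore have total area at least $A+\varepsilon/2$.

*Packing the small items.* Turn every $u\times v$ waste leaf with $u,v>\mu$ into a bin with parameters $(u-\mu,v-\mu,\mu,\mu)$. Insert the small items greedily, keeping all fills at most $1-\varepsilon/4$.

Suppose an item were left over. Then every former $u\times v$ waste leaf would hold area at least $(1-\varepsilon/4)uv-3\mu$. This also holds for leaves that did not become bins, where the bound is negative. The total packed area would be at least $A+\varepsilon/4-3\mu M(\delta)\ge A$, a contradiction.

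The losses sum to at most $\varepsilon+4\varepsilon+\varepsilon+\varepsilon/4+2\varepsilon\le9\varepsilon$. ∎

## 5. What the algorithm guesses

From now on, $k=8/\varepsilon$, $\lambda=1/(4k)$ and $c=64k$. Take the layout of Proposition 6 and apply Lemma 2 to each chain, with the items as objects. We call the result the *reference packing*, and we will modify it further. It has at most $K$ chains and profit at least $(1-10\varepsilon)\mathrm{OPT}$.

The chains were simple before rounding. So there is a set $\Lambda$ of at most $4K$ integers such that every item in a strip has a length $\ell$ with $\lfloor\log_2\ell\rfloor\in\Lambda$.

To *guess* an object means to try all of its polynomially many possible values.

### 5.1 The skeleton

Let $\mathcal X$ be the set of all numbers

$$(\text{a sum of at most }2k\text{ item sides})+m(1+\lambda)^j/c,$$

where $m,j$ are integers with $0\le m\le c^2$ and $1/(2N)\le(1+\lambda)^j\le N$. This set can be computed in polynomial time. By (R2), every position of every chain lies in $\mathcal X^2$.

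Turn empty bins into waste. In every other bin, lower $a'$ and $b'$ to the largest width and height of an item in it. Round $a$ and $b$ down to powers of $1+\lambda$. Before rounding, $ab\ge1$ and $a,b\le N$, so all four parameters now lie in $\mathcal X$. The fill is at most $(1-\varepsilon/4)(1+\lambda)^2\le1-1/c$.

Next, shrink all rectangles of the layout from the leaves upward.

- A waste leaf gets dimensions $0\times0$.
- At a cut, the dimensions of the children add in one direction, and we take their maximum in the other.
- A chain keeps its positions. Let $(\bar x,\bar y)$ be the last one. Its new width is the maximum of $\bar x$ plus the width of its child, and of all numbers $x+\ell$, where an item of length $\ell$ lies in a horizontal strip starting at a position $(x,y)$. Its height is defined symmetrically.

Restore a layout of the whole sheet by trimming cuts. All items still fit. Every side length of a node is now a signed sum of $O(K)$ elements of $\mathcal X\cup\{W,H\}$.

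The *skeleton* consists of the tree, the dimensions of its nodes and the bin parameters. It omits the individual strips and items. There are polynomially many candidates, and their geometric consistency is easy to check. So we can guess the skeleton.

### 5.2 The modes

An item in a strip has *mode 1* if its side $w_i$ is parallel to the strip, and *mode 2* otherwise. We want to decide all modes in advance.

**Lemma 7.** *We can compute in polynomial time a list of maps $\{1,\dots,n\}\to\{1,2\}$ with the following property. The contents of the strips and bins can be changed, losing at most $28\varepsilon\,\mathrm{OPT}$, so that one map in the list gives the mode of every item in a strip. Afterwards all fills are at most $1-1/(2c)$.*

*Proof.* Guess $\Lambda$ and the power of two $V$ with $V\le\mathrm{OPT}<2V$. Remove from the packing all items of profit below $\varepsilon V/n$. This loses at most $\varepsilon V$.

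Call an input item *ambiguous* if its profit is at least $\varepsilon V/n$ and both $\lfloor\log_2w_i\rfloor$ and $\lfloor\log_2h_i\rfloor$ lie in $\Lambda$. Every other item has at most one possible mode.

By (R4), an arm has at most $4c^2$ strips with thickness in any given range $[2^j,2^{j+1})$. Hence only constantly many ambiguous items lie in singles. Guess these items and their modes. It remains to treat ambiguous items in stacks.

*Types.* Group the ambiguous items into *types*, by rounding both sides down to powers of $1+1/(2c)$ and the profit down to a power of $1+\varepsilon$. There are $G=O(\log(2n))$ types. For a type $T$, let $\pi_T$ be its least profit and $m_T$ the number of its packed items.

We estimate all the $m_T$ at once, following Chekuri and Khanna [2]. Put $u_T=\varepsilon V/(G\pi_T)$ and $g_T=\lfloor m_T/u_T\rfloor$. Then $\sum_Tg_T\le2G/\varepsilon$. So the vector $(g_T)$ has at most $2^{G+2G/\varepsilon}$ possible values, and we guess it.

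Remove all packed items of the types with $g_T=0$. This loses at most $2\varepsilon V$. For any other type, $M=\lfloor(g_T+1)u_T\rfloor$ satisfies $m_T\le M\le2m_T$. Fix such a type.

*Restricting to short items.* For $r\in\{1,2\}$, let *order $r$* sort the items of the type by increasing length in mode $r$, with ties broken by index. Let $L_r$ consist of the first $M$ items in this order, or of all items if there are fewer. Let $A_r$ be the set of items of the type that lie in stacks in mode $r$.

If an item of $A_r$ is outside $L_r$, then $L_r$ contains an unpacked item, which can replace it. Repeating this gives $A_r\subseteq L_r$ for both $r$.

*Cells and pieces.* Split each $L_r$, in order $r$, into at most $1/\varepsilon$ consecutive *blocks* of size at most $s=\lceil\varepsilon M\rceil$. Partition $L_1\cup L_2$ into *cells*: two items share a cell if, for each $r$, they lie in the same block of $L_r$ or both lie outside $L_r$. Split each cell $Z$, in index order, into at most $1/\varepsilon$ consecutive *pieces* of size at most $\lceil\varepsilon|Z|\rceil$.

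The pieces depend only on the input and the guesses. There are $O(G)$ pieces over all types, so we can guess one mode for each piece. This mode applies to all items of the piece except the guessed singles. Modes that are still unspecified are chosen arbitrarily.

*A good choice exists.* In each cell $Z$, put the first $|A_1\cap Z|$ items of $(A_1\cup A_2)\cap Z$, in index order, into $A_1'$. Put the others into $A_2'$. Then $A_r'$ and $A_r$ have equally many items in every block of $L_r$.

In order $r$, the $j$-th item of $A_r'$ is therefore in the same block as the $j$-th item of $A_r$. So it comes no later than the $(j+s-1)$-th item of $A_r$, and it can take that item's place. Do this for all $j$, discarding the last $s-1$ items of each $A'_r$. This discards at most $2\varepsilon M$ items.

In each cell $Z$, at most one piece meets both $A_1'$ and $A_2'$. Such a piece has at least two items, so $\varepsilon|Z|>1$ and its size is at most $2\varepsilon|Z|$. Discard the items of $A_1'\cup A_2'$ in these pieces. There are at most $4\varepsilon M$ of them. Every piece is now used in stacks in only one mode.

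We have vacated at most $6\varepsilon M\le12\varepsilon m_T$ places. Over all types this costs at most $24\varepsilon\,\mathrm{OPT}$. Every other place holds an item of the same type and mode as its original occupant, and of no greater length. These replacements cost at most $\varepsilon\,\mathrm{OPT}$. Fills are now at most $(1-1/c)(1+1/(2c))\le1-1/(2c)$. ∎

Guess the correct map. Every item now has a fixed length $\ell_i$ and thickness $t_i$.

We divide strips and items into *families*. Without rotations there are two: horizontal strips with mode-1 items, and vertical strips with mode-2 items. With rotations, all strips and items form one family. In both cases, an item may be put into any stack of its family that is long enough and has room.

## 6. Sweeping all chains at once

We first use the spare room to limit the competition between strips.

**Lemma 8.** *There is a constant $D$ for which items can be moved between strips, with no loss of profit, so that all fills are at most $1-1/(4c)$ and the following hold in each family.*

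- **(S1)** *For every $\ell$, at most $D$ strips have length at least $\ell$ and contain an item of length at most $\ell$.*
- **(S2)** *For every nonempty strip $C$, at most $D$ strips have length at least $\ell(C)$ and thickness at least $t(C)$.*

*Proof.* Put $\nu=1/(16Kc^3)$ and $D=2K(2k+c^2/\nu)$, and fix a family. Let $\theta(\ell)$ be the largest thickness of a stack of length at least $\ell$, or 0 if there is none. This function is non-increasing.

Call a strip $C$ *$\ell$-admissible* if $\ell(C)\ge\ell$ and $t(C)\ge\nu\theta(\ell)$. In each of the at most $2K$ arms, the strips of length at least $\ell$ form a prefix. So by (R5), at most $D$ strips are $\ell$-admissible.

Whenever an item $i$ lies in a strip that is not $\ell_i$-admissible, move it to a stack attaining $\theta(\ell_i)$. A stack $C^*$ receives items only from strips thinner than $\nu t(C^*)$. By (R4), these items have total thickness at most

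$$2K\cdot2c^2\nu\,t(C^*)=t(C^*)/(4c).$$

This proves the bound on fills.

Every item $i$ in a strip now lies in an $\ell_i$-admissible strip $C$. Since $\theta$ is non-increasing, $C$ is $\ell$-admissible for all $\ell\in[\ell_i,\ell(C)]$. This proves (S1). In particular, a nonempty strip $C$ is $\ell(C)$-admissible. So is every strip that is at least as long and at least as thick, which proves (S2). ∎

For a strip $C$, let $\bar z(C)$ be the scale of the last strip before $C$ in the *other* arm of its chain, or 0 if there is none. Define the key

$$\kappa(C)=z(C)\,\bar z(C).$$

This is the product of the latest horizontal scale and the latest vertical scale. It is therefore non-decreasing along each chain.

The *sweep order* sorts all strips of all chains by $\kappa$, breaking ties consistently with the chain orders. Given a prefix of the sweep order, call its strips *past* and all other strips *future*.

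In each family, list the nonempty strips by non-increasing length, with ties in a fixed order. An *alternation* is a pair of neighbours in such a list of which one is past and the other is future.

**Lemma 9.** *There is a constant $\Delta$ such that every prefix of the sweep order gives at most $\Delta$ alternations in total.*

*Proof.* Fix two arms in the same family, possibly equal. Let $P$ be the set of nonempty past strips of the first arm, and $F$ the set of nonempty future strips of the second.

Every alternation is also an alternation of the sublist $P\cup F$ for some pair of arms. There are at most $4K^2$ pairs, so it suffices to bound the alternations of one such sublist by a constant. Deleting a strip from the sublist removes at most two alternations. So we may delete constantly many strips.

Assume that $P$ and $F$ are nonempty. Let $C$ be the last strip of $P$ and $C'$ the first strip of $F$, each in its chain order. Then $z(C)\bar z(C)\le z(C')\bar z(C')$. Hence at least one of the following cases holds.

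*Case 1: $z(C)\le z(C')$.* Let $\varphi$ be the least thickness in $F$. By (R1), $\varphi\ge z(C')/c$. By (R2), the strips of $P$, apart from at most $2k$ singles, have total thickness at most $c\,z(C)\le c^2\varphi$. So at most $2k+c^2$ strips of $P$ are thicker than $\varphi$. Delete them.

If any strips of $P$ remain, apply (S2) to the shortest one. At most $D$ strips of $F$ are at least as long as it. Delete these too. Now every strip of $P$ is longer than every strip of $F$, so at most one alternation remains.

*Case 2: $\bar z(C)\le\bar z(C')$.* The length of a strip of $P$ is a fixed number minus the total thickness of a prefix of the other arm of its chain. This prefix ends before $C$. By (R2), the strips of that other arm before $C$ have total thickness at most $c\,\bar z(C)$, apart from at most $2k$ singles. So the lengths in $P$ lie in at most $2k+1$ intervals, each of length at most $c\,\bar z(C)$.

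Two strips of $F$ with different lengths are separated in their chain by a strip of the other arm that comes after $C'$. By (R1), their lengths differ by at least $\bar z(C')/c\ge\bar z(C)/c$. So each of the intervals contains at most $c^2+1$ distinct lengths from $F$. This also holds when $\bar z(C)=0$, since the intervals are then points.

By (S1), at most $D$ nonempty strips share any one length. Delete the at most $(2k+1)(c^2+1)D$ strips of $F$ whose lengths lie in the intervals. The strips of $P$ now form at most $2k+1$ runs, so at most $4k+2$ alternations remain. ∎

## 7. The dynamic program

Fix a guessed skeleton and a guessed map of modes. Sort the items of each family by non-increasing length, with ties broken by index. Concatenate these lists into one *item list*. Put $Q=4cn$. We round loads as in the algorithm for constantly many containers in [9].

A *record* describes a strip. It consists of:

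- a chain of the skeleton;
- start and end positions in $\mathcal X^2$ that differ by an increase in exactly one coordinate;
- a kind, single or stack;
- a load in $\{0,\dots,Q\}$;
- a flag, *placed* or *unplaced*.

The chain and the positions determine the direction, length and thickness of the strip.

An item $i$ may enter a record $C$ of its family if $\ell_i\le\ell(C)$ and $t_i\le t(C)$. It adds $Q$ to the load of a single, and $\lceil Qt_i/t(C)\rceil$ to the load of a stack.

An item may enter a bin $(a,b,a',b')$ if, in a permitted orientation, its width is at most $a'$ and its height is at most $b'$. It adds $\lceil Qw_ih_i/(ab)\rceil$ to the load of the bin.

**States.** A state consists of:

- a current position in $\mathcal X^2$ for each chain;
- a load in $\{0,\dots,Q\}$ for each bin;
- at most $(\Delta+1)D+1$ *open* records;
- a set of *processed* items that is a union of at most $\Delta+5$ intervals of the item list.

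There are polynomially many states.

**Moves.** The following moves are allowed whenever the result is again a state.

1. *Open* an unplaced record with load 0.
2. *Place* an unplaced open record whose start is the current position of its chain. Its end becomes the current position.
3. *Process* an unprocessed item $i$. Either discard it, or put it into an open record or a bin and gain $p_i$.
4. *Close* a placed record, removing it from the state.

In the initial state, all positions and loads are zero, and nothing is open or processed. In a final state, no record is open and each chain has reached the hole prescribed by the skeleton.

The state graph is acyclic. Moves 2 and 3 cannot be undone, and moves 1 and 4 both increase the number of unplaced records minus the number of placed records. So a most profitable path from the initial state to a final state can be found in polynomial time.

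**Every such path gives a feasible packing.** Each opened record is placed exactly once. The records placed in a chain are consecutive strips that end at the prescribed hole. Loads are rounded up and never exceed $Q$, so the contents of every strip and bin fit. Each item is processed at most once. The path therefore describes a guillotine packing of the same profit.

**The reference packing gives such a path.** Assume the guesses are correct. All its fills are at most $1-1/(4c)$. So each of its stacks and bins has rounded load at most $Q(1-1/(4c))+n=Q$.

In each family, merge the list of nonempty strips with the list of items by non-increasing length. Put strips before items of equal length. The *owner* of an item is the last strip preceding it in this merged list. The items owned by one strip form an interval of the item list.

Every item packed in a strip comes after that strip. So items without an owner lie in no strip. Process them first, in list order, putting them into their bins or discarding them.

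Then perform one round for each strip $C$, in sweep order.

1. Open $C$ and every strip that contains an item owned by $C$, unless already open.
2. Place $C$.
3. Process the items owned by $C$ in list order, treating each as the reference packing does.
4. Close every placed strip all of whose contents have been processed.

Step 2 is legal because the sweep order respects each chain. It remains to check the two size limits on states.

*Processed items.* Between rounds, an item with an owner is processed exactly when its owner is past. By Lemma 9, these items form at most $\Delta+2$ intervals. Items without an owner add at most two intervals, and the current round adds at most one.

*Open records.* Suppose a strip $C$ is open between rounds. It has been opened but not closed. So among $C$ and the owners of its contents, some strip is past and some strip is future. Hence there is an alternation in the merged list between $C$ and some item $i$ contained in $C$.

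Let $C''$ be the second strip of this alternation. Then $\ell_i\le\ell(C'')\le\ell(C)$. By (S1), each alternation accounts for at most $D$ such strips $C$. So at most $\Delta D$ records are open between rounds.

During the round of a strip $C$, any other newly opened strip has length at least $\ell(C)$ and contains an item of length at most $\ell(C)$. By (S1), there are at most $D$ of these. So at most $(\Delta+1)D+1$ records are ever open, and the path exists.

**Proof of Theorem 1.** Run the dynamic program for every consistent skeleton and every map from Lemma 7, and return the best packing found. All numbers involved are rationals of polynomial bit length, so the total running time is polynomial.

Every packing found is feasible. For the correct guesses, its profit is at least that of the reference packing, which is at least $(1-38\varepsilon)\mathrm{OPT}$. Rescaling $\varepsilon$ gives the stated guarantee. Integer coordinates can be obtained by shrinking the pieces of the final cutting tree from the leaves upward.

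For a fixed number of sheets, let $N$ be the largest sheet side and apply Proposition 6 to each sheet of an optimal solution. The skeleton becomes a forest, and $K$ is multiplied by the number of sheets. Sections 5–7 are otherwise unchanged. ∎
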